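\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\rd}{\mathrm{d}}
\newcommand{\met}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\dm}{\,\mathrm{d}\mathfrak{m}}
\newcommand{\Ball}{\mathsf{B}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfk}{\mathsf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
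\newcommand{\Haus}{\mathcal{H}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hodge}{\Delta_{\mathrm{H}}}
\newcommand{\Hb}{H_{\mathrm{b}}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Spectral convergence on 1-forms]{Spectral convergence of the Hodge Laplacian on $1$-forms under lower Ricci bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M_i)$ be a noncollapsing sequence of closed Riemannian $n$-manifolds with $\Ric\geq K$, or of $\RCD(K,n)$ spaces, which converges to a compact space $M$ in the Gromov--Hausdorff sense. We prove that the eigenvalues of the Hodge Laplacian on $1$-forms satisfy
\[
\lim_{i\to\infty}\lambda_j(M_i)=\lambda_j(M)
\]
for every $j$, and that eigenforms subconverge in a uniform sense. The convergence of the eigenvalues was known under two-sided Ricci bounds.

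The result persists if the negative part of the Ricci curvature only obeys a strong Kato bound. In contrast to the two-sided case, it fails for the connection Laplacian, already on nonnegatively curved $2$-spheres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection*{Background}
Fukaya conjectured \cite{Fu}, and Cheeger and Colding proved \cite{CC00}, that the eigenvalues of the Laplacian on functions are continuous under measured Gromov--Hausdorff convergence with a lower Ricci bound. The same is true for $\RCD$ spaces \cite{GMS} and under Kato bounds on the Ricci curvature \cite{CMT1}.

The Ricci tensor is also the curvature term in Bochner's formula for $1$-forms. Moreover, every compact $\RCD(K,N)$ space $M$ carries a Hodge Laplacian $\Hodge$ on $1$-forms, constructed by Gigli \cite{Gi18}, with discrete spectrum
\[
0\leq\lambda_1(M)\leq\lambda_2(M)\leq\dots,
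\]
listed with multiplicity \cite{Br,HZ}. One is thus led to ask whether Fukaya's conjecture holds for $1$-forms. Collapsing must be excluded, as flat tori shrinking to a circle show; see \cite{Lo} for the collapsing theory under sectional curvature bounds. For noncollapsing sequences of manifolds, Honda \cite[Thm.~1.1]{Ho17} gave a positive answer under a \emph{two-sided} bound $\vert\Ric\vert\leq K$. His theorem is, for instance, a main ingredient of \cite{HM}. To our knowledge, the question has remained open under a lower bound alone.

Compactness is not the obstacle, since Rellich-type theorems for tensors are available \cite{Ho18,HZ}. The difficulty is to identify the limit operator. The form domain of $\Hodge$ is the closure $\smash{H^{1,2}_{\mathrm H}}$ of the test forms. A limit of eigenforms is a priori only weakly differentiable, i.e.~it lies in Gigli's space $\smash{W^{1,2}_{\mathrm H}}$, and these two spaces are not known to agree. The limit spectrum might therefore belong to a different self-adjoint realization, which could depend on the sequence. Under two-sided Ricci bounds, the singular set of the limit is closed and small, so one can cut it off. Under a lower bound it may be dense.

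\subsubsection*{Convergence of the spectrum}
Our first result settles the question. Throughout, $n\geq 2$ and $\Haus^n$ is the $n$-dimensional Hausdorff measure.

\begin{theorem}\label{Th:Ricci}
Let $(M_i,\met_i,\Haus^n)$ be compact $\RCD(K,n)$ spaces, for instance closed Riemannian $n$-manifolds with $\Ric\geq K$. Suppose that $\inf_i\Haus^n[M_i]>0$ and that $M_i$ converges to a compact metric space $M$ in the Gromov--Hausdorff sense. Then for every $j\geq1$,
\[
\lim_{i\to\infty}\lambda_j(M_i)=\lambda_j(M).
\]
Moreover, along a subsequence, any given orthonormal bases of eigenforms on $M_i$ converge to an orthonormal basis of eigenforms on $M$. They converge uniformly in the sense of Definition~\ref{Def:Conv}, and their differentials and codifferentials converge strongly in $L^2$.
\end{theorem}

The spaces are allowed to have boundary. By compactness, Theorem~\ref{Th:Ricci} has a consequence in which no singular space appears.

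\begin{corollary}\label{Cor:Unif}
Given $n,j,K$ and $D,v,\varepsilon>0$, there exists $\tau>0$ with the following property. If two closed connected Riemannian $n$-manifolds $M$ and $M'$ with $\Ric\geq K$, diameter at most $D$ and volume at least $v$ have Gromov--Hausdorff distance at most $\tau$, then $\vert\lambda_j(M)-\lambda_j(M')\vert\leq\varepsilon$.
\end{corollary}

\subsubsection*{Ricci bounds in the Kato class}
The lower bound need not be pointwise. On a closed manifold with heat kernel $\sfp$, let $\sfk\geq0$ be the smallest function with $\Ric\geq-\sfk$. Following Carron, Mondello and Tewodrose \cite{CMT1}, a \emph{strong Kato bound} is an estimate
\begin{equation}\label{Eq:Kato}
\sup_{x\in M}\int_0^t\!\!\int_M\sfp(s,x,\cdot)\,\sfk\,\rd\Haus^n\,\rd s\leq\kappa(t),\qquad t\in(0,1],
\end{equation}
where $\kappa$ is nondecreasing and $\smash{\int_0^1\sqrt{\kappa(t)}\,t^{-1}\,\rd t<\infty}$. Limits of such manifolds need not be $\RCD$ spaces. We define their Hodge Laplacian intrinsically in Section~\ref{Sub:Limit}, by Gigli's recipe.

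\begin{theorem}\label{Th:Kato}
The conclusions of Theorem~\ref{Th:Ricci} and Corollary~\ref{Cor:Unif} hold for closed connected Riemannian $n$-manifolds if the bound $\Ric\geq K$ is replaced by \eqref{Eq:Kato} with a fixed function $\kappa$.
\end{theorem}

This covers integral curvature bounds. If $\sfp(t,\cdot,\cdot)\leq A\,t^{-n/2}$ for $t\leq1$ and $\Vert\sfk\Vert_{L^q}\leq A$ for some $q>n/2$, then H\"older's inequality, as in the Kato criterion of \cite{BR,Gu}, gives \eqref{Eq:Kato} with $\kappa(t)=C\,t^{1-n/(2q)}$.

\subsubsection*{Mean value inequalities at a variable radius}
One step of the proof parallels a principle from the work of Braun and Rigoni on Lipschitz manifolds \cite{BR}, which in the smooth case is due to G\"uneysu \cite{Gu}. To every point they attach its Euclidean radius, below which the space resembles a model. At that scale an $L^1$-mean value inequality turns integral bounds into pointwise ones. The constant is uniform, and all nonuniformity is moved into the radius.

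In our setting there need not be a Euclidean scale at a singular point. We take \emph{cones} as models and define, by analogy with the Euclidean radius, a \emph{conical radius} that is positive everywhere. The argument has three steps.
\begin{itemize}
\item For an eigenform $\omega$, Bochner's formula bounds the heat potential of $\vert\nabla\omega\vert^2$. Hence, around every point, $\omega$ is almost parallel at most scales.
\item A parallel form on a cone is the differential of its contraction with the radial field $r\,\partial_r$. So below the conical radius, an almost parallel form is almost exact on average. The mean value inequality improves this to an $L^\infty$-estimate. Consequently, every limit of eigenforms is a \emph{uniform} limit of test forms (Theorem~\ref{Th:Uniform}).
\item These test forms come with no bound on their energy. Nevertheless, an induction over Gram determinants shows that uniform approximability forces the limit into the form domain (Proposition~\ref{Pr:Domain}).
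\end{itemize}

The approximate radial field in the second step is that of Cheeger and Colding \cite{CC96}, and our treatment of converging tensors follows \cite{AH,Ho18,KS}. The new ingredients are Theorem~\ref{Th:Uniform} and Proposition~\ref{Pr:Domain}. They use no estimate on the size of the singular set. They bypass the question whether $\smash{H^{1,2}_{\mathrm H}=W^{1,2}_{\mathrm H}}$, which we do not answer.

\subsubsection*{Sharpness}
Honda's theorem also gives the convergence of the spectrum of the connection Laplacian. We show in Example~\ref{Ex:Connection} that this part of it is false without the upper Ricci bound. Theorem~\ref{Th:Ricci} does not extend to $2$-forms either, see Example~\ref{Ex:Kummer}.

\subsubsection*{Organization}
Section~\ref{Sec:Calculus} collects the known facts we need and sets up the calculus on limit spaces. Section~\ref{Sec:Uniform} introduces the conical radius and proves the uniform convergence of eigenforms. Section~\ref{Sec:Spectral} identifies their limits, proves the results stated above, and gives the examples.

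\section{Calculus on noncollapsed spaces and their limits}\label{Sec:Calculus}

\subsection{The spaces}
Fix $n$ and $D,v>0$. Let $\cM$ be one of the following two classes, whose members are required to have diameter at most $D$ and to satisfy $\Haus^n[M]\geq v$.
\begin{itemize}
\item[(R)] The $\RCD(K,n)$ spaces $(M,\met,\Haus^n)$, for a fixed $K\leq0$. Here we put $\sfk:=-K$ and $\kappa(t):=-Kt$, so that \eqref{Eq:Kato} holds.
\item[(K)] The closed connected Riemannian $n$-manifolds obeying \eqref{Eq:Kato}, for a fixed $\kappa$. After a common rescaling we assume $\kappa(1)\leq1/(16n)$.
\end{itemize}
Let $\smash{\overline{\cM}}$ be the Gromov--Hausdorff closure of $\cM$. We write $\meas:=\Haus^n$. Constants $C\geq1$ depend only on $\cM$, and constants $C_\Lambda$ also depend on a parameter $\Lambda$. Both may vary between occurrences. Pointwise relations between tensors are meant $\meas$-a.e.

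\subsubsection{Volume and heat kernel}
The following facts are due to \cite{AH,DPG,GMS,JLZ} in case (R), where $\smash{\overline{\cM}=\cM}$, and to \cite{Ca,CMT1,CMT2} in case (K).

The set $\smash{\overline{\cM}}$ is compact. If $M_i\in\cM$ converges to $M$, then the measures $\meas$ converge weakly as well. On every $\smash{M\in\overline{\cM}}$, for all $x\in M$ and $r\in(0,D]$,
\begin{equation}\label{Eq:Volume}
C^{-1}r^n\leq\meas[\Ball_r(x)]\leq C\,r^n,\quad\text{and}\quad\vartheta(x):=\lim_{r\to0}r^{-n}\,\meas[\Ball_r(x)]\text{ exists}.
\end{equation}
The Cheeger energy of $M$ is quadratic. Its generator $\Delta\leq0$ has discrete spectrum, and the kernel of $\sfP_t:=\mathrm e^{t\Delta}$ has total mass one and satisfies, for $t\in(0,1]$,
\begin{equation}\label{Eq:Gauss}
C^{-1}\,t^{-n/2}\,\mathrm e^{-C\met^2(x,y)/t}\leq\sfp(t,x,y)\leq C\,t^{-n/2}\,\mathrm e^{-\met^2(x,y)/(Ct)}.
\end{equation}
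In particular,
\begin{equation}\label{Eq:Moment}
\int_M\sfp(t,x,\cdot)\,\met^2(x,\cdot)\dm\leq C\,t.
\end{equation}

Finally, if $M_i\to M$, the eigenvalues $\mu_{j,i}$ of $-\Delta$ on $M_i$ converge to the eigenvalues $\mu_j$ on $M$. Along a subsequence, there are orthonormal bases of eigenfunctions such that, for every $j$, the $\varphi_{j,i}$ are equi-Lipschitz and
\begin{equation}\label{Eq:Eigenfunctions}
\varphi_{j,i}\to\varphi_j\quad\text{uniformly as }i\to\infty.
\end{equation}

Let $\cA$ be the space of finite linear combinations of eigenfunctions, and let $\cB:=W^{1,2}(M)\cap L^\infty(M)$. The space $\cA$ is dense in $\Dom(\Delta)$, in $W^{1,2}(M)$ and in $\mathrm C(M)$. Every element of $\cB$ is the $W^{1,2}$-limit of a uniformly bounded sequence in $\cA$. For the last two assertions, apply $\sfP_t$, which maps $L^2$ boundedly to $L^\infty$, and truncate the eigenfunction expansion.

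\subsubsection{Differential forms}\label{Sub:Forms}
Tensors are understood in the sense of the cotangent module \cite{Gi18}, and we identify vectors with covectors. The operator $\delta$ is the adjoint of $\rd\colon W^{1,2}(M)\to L^2(T^*M)$. Two-forms are viewed as antisymmetric tensors, but carry their usual norm.

Let $M\in\cM$. The facts in this paragraph are taken from \cite[Ch.~3]{Gi18} and \cite{Br,DPG,Han} in case (R), and are classical in case (K). The cotangent module has dimension $n$, and we write $g$ for its metric tensor. The operator $\Hodge\geq0$ is associated with the closed form
\begin{equation}\label{Eq:Energy}
\cE(\omega):=\int_M\big[\vert\rd\omega\vert^2+\vert\delta\omega\vert^2\big]\dm.
\end{equation}
Its domain $H$ is the closure of the span of the forms $f\,\rd h$, where $f$ and $h$ are Lipschitz with $\Delta f,\Delta h\in W^{1,2}(M)$. Let $\Hb$ consist of the bounded elements of $H$. Every $\omega\in H$ has a covariant derivative $\nabla\omega\in L^2$, whose first slot is the direction of differentiation, and
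\begin{equation}\label{Eq:Antisym}
\rd\omega(\xi,\eta)=\nabla\omega(\xi,\eta)-\nabla\omega(\eta,\xi).
\end{equation}
If $f\in\Dom(\Delta)$, then $\rd f\in H$, the tensor $\Hess f:=\nabla\rd f$ is symmetric, and $\tr\Hess f=\Delta f$. If $\xi,\eta\in\Hb$, then $\langle\xi,\eta\rangle\in\cB$ and
\begin{equation}\label{Eq:Leibniz}
\rd\langle\xi,\eta\rangle=\nabla\xi(\cdot,\eta)+\nabla\eta(\cdot,\xi).
\end{equation}
Consequently, for $f,h,u\in\cA$,
\begin{equation}\label{Eq:Hess}
2\Hess f(\rd h,\rd u)=\langle\rd h,\rd\langle\rd f,\rd u\rangle\rangle+\langle\rd u,\rd\langle\rd f,\rd h\rangle\rangle-\langle\rd f,\rd\langle\rd h,\rd u\rangle\rangle.
\end{equation}
For $\omega\in\Hb$ and Lipschitz $\psi\geq0$, Bochner's inequality reads
\begin{equation}\label{Eq:Bochner}
\int_M\Big[\psi\,\vert\nabla\omega\vert^2+\frac12\langle\rd\psi,\rd\vert\omega\vert^2\rangle\Big]\dm\leq\cE(\omega,\psi\,\omega)+\int_M\psi\,\sfk\,\vert\omega\vert^2\dm.
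\end{equation}
The semigroup $\sfH_t:=\mathrm e^{-t\Hodge}$ satisfies, for $f\in W^{1,2}(M)$, $\omega\in L^2$ and $t\in(0,1]$,
\begin{equation}\label{Eq:Domination}
\sfH_t\rd f=\rd\sfP_tf,\qquad\vert\sfH_t\omega\vert^2\leq C\,\sfP_t\vert\omega\vert^2.
\end{equation}

In case (K), the last bound follows from $\vert\sfH_t\omega\vert\leq\mathrm e^{t(\Delta+\sfk)}\vert\omega\vert$ \cite{HSU}, the Cauchy--Schwarz inequality in the Feynman--Kac formula, and Khasminskii's lemma, which gives the constant $(1-2\kappa(1))^{-1}$; see \cite{Gu}.

Integrating \eqref{Eq:Kato} in $x$ shows $\Vert\sfk\Vert_{L^1}\leq C$. Thus \eqref{Eq:Bochner} with $\psi=1$ yields
\begin{equation}\label{Eq:Gaffney}
\Vert\nabla\omega\Vert_{L^2}^2\leq\cE(\omega)+C\,\Vert\omega\Vert_{L^\infty}^2.
\end{equation}

\subsubsection{Laplacian comparison}

\begin{lemma}\label{Le:Comparison}
For every $\varepsilon>0$ there exists $r_0>0$ such that for all $M\in\cM$, $x\in M$ and $r\leq r_0$, there is a Lipschitz function $\varrho$ on $M$ with
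\[
\met(x,\cdot)\leq\varrho\leq(1+\varepsilon)\,\met(x,\cdot),\qquad1\leq\vert\rd\varrho\vert\leq1+\varepsilon,
\]
whose measure-valued Laplacian obeys $\boldsymbol\Delta(\varrho^2/2)\leq(n+\varepsilon)\,\meas$ on $\Ball_{7r}(x)$.
\end{lemma}

\begin{proof}
In case (R), take $\varrho:=\met(x,\cdot)$ and use the comparison theorem of \cite{Gi15}. In case (K), put $a:=\kappa(r^2)$. By the main theorem of \cite{CMT2}, there is $h\in\mathrm C^2(M)$ with $0\leq h\leq4a$ such that $(M,\mathrm e^{2h}g,\mathrm e^{2h}\meas)$ is an $\RCD(-4a/r^2,n+4(n-2)^2a)$ space. This change does not affect the Dirichlet energy, hence not $\boldsymbol\Delta$. Let $\varrho$ be the distance from $x$ in the new metric, apply the same comparison theorem, and note that $a\to0$ as $r\to0$.
\end{proof}

\subsection{Convergence of tensors}\label{Sub:Conv}
We now fix a sequence $M_i\in\cM$ converging to $M$, together with bases as in \eqref{Eq:Eigenfunctions}. For $f=\sum_jc_j\varphi_j\in\cA$ we put $f_i:=\sum_jc_j\varphi_{j,i}$. An \emph{elementary tensor} of order $l\geq0$ on $M$ is a finite sum
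\[
S=\sum f^0\,\rd f^1\otimes\dots\otimes\rd f^l
\]
with all functions in $\cA$. It is always given with such a representation, and $S_i$ denotes the tensor on $M_i$ obtained by replacing every $f$ by $f_i$. The $S_i$ are uniformly bounded, and elementary tensors are dense in $L^2$.

\begin{definition}\label{Def:Conv}
Tensors $T_i$ on $M_i$ converge to a tensor $T$ on $M$
\begin{enumerate}[label=\textnormal{\alph*.}]
\item \emph{weakly} if they are bounded in $L^2$ and $\int\langle T_i,S_i\rangle\dm\to\int\langle T,S\rangle\dm$ for every elementary $S$,
\item \emph{strongly} if for every $\varepsilon>0$ there is an elementary $S$ with $\Vert T-S\Vert_{L^2}\leq\varepsilon$ and $\limsup_i\Vert T_i-S_i\Vert_{L^2}\leq\varepsilon$,
\item \emph{uniformly} if the preceding condition holds with $L^\infty$ in place of $L^2$.
\end{enumerate}
\end{definition}

The next rules are standard in case (R) \cite{AH,Ho18}. We include a proof which covers both cases.

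\begin{lemma}\label{Le:Rules}
The following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Every $L^2$-bounded sequence has a weakly convergent subsequence. The $L^2$-norm is weakly lower semicontinuous, and strong convergence is equivalent to weak convergence together with convergence of the norms. The scalar product of a weakly and a strongly convergent sequence converges.
\item If $T_i\to T$ weakly, then $\Vert T\Vert_{L^\infty}\leq\limsup_i\Vert T_i\Vert_{L^\infty}$.
\item Tensoring or contracting with a uniformly bounded, strongly convergent sequence of functions or $1$-forms preserves both strong and weak convergence.
\item If functions $u_i$ are bounded in $W^{1,2}$ and converge weakly to $u$, then they converge strongly, $u\in W^{1,2}(M)$, and $\rd u_i\to\rd u$ weakly.
\end{enumerate}
\end{lemma}

\begin{proof}
For functions, weak and strong convergence mean weak and strong convergence of the Fourier coefficients in $\ell^2$. This gives (iv) except for its last claim, since $\mu_{j,i}\to\mu_j$ and $\mu_j\to\infty$. Products of elements of $\cA$ converge strongly by \eqref{Eq:Eigenfunctions} and the convergence of the measures. Approximating one factor after the other by elements of $\cA$, the same follows for products of uniformly bounded functions that converge strongly to bounded limits.

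For $f,h,u\in\cA$ we have
\[
2\int u\,\langle\rd f,\rd h\rangle\dm=\int\big[fh\,\Delta u-uf\,\Delta h-uh\,\Delta f\big]\dm,
\]
so $\langle\rd f_i,\rd h_i\rangle\to\langle\rd f,\rd h\rangle$ weakly. By \eqref{Eq:Leibniz} and \eqref{Eq:Gaffney} these functions are bounded in $W^{1,2}$, hence they converge strongly. It follows that $\Vert S_i\Vert_{L^2}\to\Vert S\Vert_{L^2}$ for every elementary $S$. This says that the $L^2$-spaces of tensors converge in the sense of \cite[Sec.~2]{KS}, and (i) holds for any such sequence of Hilbert spaces.

A product or contraction of two elementary tensors is a sum of terms of the form $w_i\,\rd f_i^1\otimes\dots\otimes\rd f_i^l$ with strongly convergent $w_i$. It therefore converges strongly. In the situation of (ii) we infer that $f_iT_i\to fT$ weakly for every $f\in\cA$. Hence $\Vert fT\Vert_{L^2}\leq\Vert f\Vert_{L^2}\limsup_i\Vert T_i\Vert_{L^\infty}$, which gives (ii) by density of $\cA$ and Fatou's lemma.

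The strong case of (iii) follows by approximating first the possibly unbounded factor, and then the bounded one, by elementary tensors. The weak case follows from (i), because tensoring and contracting are adjoint to each other. Finally, $\delta(f_i\,\rd h_i)=-\langle\rd f_i,\rd h_i\rangle-f_i\,\Delta h_i$ converges strongly, which gives the last claim of (iv).
\end{proof}

\subsection{The Hodge Laplacian of the limit}\label{Sub:Limit}

\subsubsection{Weak covariant derivatives}
Let $f\in\cA$. By \eqref{Eq:Gaffney} and Lemma~\ref{Le:Rules}, the tensors $\Hess f_i$ are bounded in $L^2$, and each of their weak limits satisfies \eqref{Eq:Hess} on $M$. Thus they converge weakly to the unique tensor with this property. We denote it by $\Hess f$; it is symmetric.

Let $W$ be the space of all bounded $1$-forms $\xi\in\Dom(\delta)$ on $M$ for which there is a $2$-tensor $\nabla\xi\in L^2$ such that, for every $f\in\cA$, we have $\langle\xi,\rd f\rangle\in\cB$ and
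\begin{equation}\label{Eq:Weak}
\rd\langle\xi,\rd f\rangle=\nabla\xi(\cdot,\rd f)+\Hess f(\cdot,\xi).
\end{equation}
The tensor $\nabla\xi$ is unique, and we define $\rd\xi$ by \eqref{Eq:Antisym}. The space $W$ is a module over the algebra $\cB$, with
\begin{equation}\label{Eq:Module}
\nabla(\psi\,\xi)=\rd\psi\otimes\xi+\psi\,\nabla\xi,\qquad\delta(\psi\,\xi)=\psi\,\delta\xi-\langle\rd\psi,\xi\rangle.
\end{equation}

Call a sequence $\xi_i\in\Hb(M_i)$ \emph{admissible} if it converges strongly and both $\Vert\xi_i\Vert_{L^\infty}$ and $\cE(\xi_i)$ are bounded. Every elementary $1$-form gives such a sequence.

\begin{lemma}\label{Le:Admissible}
The limit $\xi$ of an admissible sequence belongs to $W$, and $\nabla\xi_i\to\nabla\xi$, $\rd\xi_i\to\rd\xi$ and $\delta\xi_i\to\delta\xi$ weakly. If $\eta$ is another such limit, then $\langle\xi,\eta\rangle\in\cB$ and \eqref{Eq:Leibniz} holds.
\end{lemma}

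\begin{proof}
By \eqref{Eq:Gaffney}, the $\nabla\xi_i$ are bounded in $L^2$. Lemma~\ref{Le:Rules} lets us pass to the limit in \eqref{Eq:Leibniz} for the pair $\xi_i,\rd f_i$, and in $\int f_i\,\delta\xi_i\dm=\int\langle\rd f_i,\xi_i\rangle\dm$. This shows $\xi\in W$ and identifies all weak limit points of $\nabla\xi_i$ and $\delta\xi_i$. Now pass to the limit in \eqref{Eq:Leibniz} for the pair $\xi_i,\eta_i$.
\end{proof}

\subsubsection{The form domain}
An elementary $1$-form $S=\sum f\,\rd h$ thus lies in $W$, and
\begin{equation}\label{Eq:Elementary}
\rd S=\sum\rd f\wedge\rd h,\qquad\delta S=-\sum\big[\langle\rd f,\rd h\rangle+f\,\Delta h\big].
\end{equation}
In particular, $\rd S_i\to\rd S$ and $\delta S_i\to\delta S$ strongly.

\begin{lemma}\label{Le:Closure}
The form \eqref{Eq:Energy} on the elementary $1$-forms of $M$ is closable. The domain $H$ of its closure, and the space $\Hb$ of bounded elements of $H$, have the following properties.
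\begin{enumerate}[label=\textnormal{(\roman*)}]
\item On $H\cap W$, the differential obtained by closure is given by \eqref{Eq:Antisym}.
\item $\Hb$ is a module over $\cB$.
\item If $M$ is an $\RCD$ space, then $(\cE,H)$ is Gigli's Hodge energy.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi\in W$ and $f,h,u\in\cA$, \eqref{Eq:Weak} gives
\[
\int_Mu\,\nabla\xi(\rd h,\rd f)\dm=\int_M\big[\langle\xi,\rd f\rangle\,\delta(u\,\rd h)-u\,\Hess f(\rd h,\xi)\big]\dm.
\]
The right-hand side is $L^2$-continuous in $\xi$. So $\rd$ is closable on $W$. Since $\delta$ is closed, this proves closability and (i).

For fixed $h\in\cA$, \eqref{Eq:Elementary} shows $\cE(f\,\rd h)\leq c_h\Vert f\Vert_{W^{1,2}}^2$. Hence $f\,\rd h\in H$, and \eqref{Eq:Elementary} holds, for every $f\in W^{1,2}(M)$. It follows that multiplication by a Lipschitz function $\psi$ is a bounded operator on $H$, with $\rd(\psi\,\xi)=\rd\psi\wedge\xi+\psi\,\rd\xi$. Given $\xi\in\Hb$ and $\psi\in\cB$, take uniformly bounded $\psi^l\in\cA$ converging to $\psi$ in $W^{1,2}$ and a.e. Then $\psi^l\xi$ is Cauchy in $H$ by dominated convergence, which proves (ii).

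Since $\cA$ is dense in $\Dom(\Delta)$, the space $H$ contains $\rd h$ for every $h\in\Dom(\Delta)$. It therefore contains all of Gigli's test forms, with the same energy. As elementary forms are test forms, (iii) follows.
\end{proof}

We define $\Hodge$ on $M$ as the operator associated with $(\cE,H)$, and $\lambda_j(M)$ as its $j$-th min-max value. By \eqref{Eq:Elementary}, these objects depend only on the metric space $M$. In case (K), the discreteness of the spectrum will be obtained in Section~\ref{Sub:Proof}.

\section{Uniform convergence of eigenforms}\label{Sec:Uniform}

Fix $\Lambda>0$. By a \emph{$\Lambda$-eigenform} on a space in $\cM$ we mean a $1$-form $\omega$ with $\Vert\omega\Vert_{L^2}=1$ and $\Hodge\omega=\lambda\,\omega$ for some $\lambda\leq\Lambda$. We measure its deviation from being parallel by
\[
E_\omega(x,r):=r^{2-n}\int_{\Ball_{2r}(x)}\vert\nabla\omega\vert^2\dm.
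\]

\subsection{Consequences of the heat kernel bounds}
In this subsection, $M$ is any space in $\cM$.

\begin{lemma}\label{Le:Eigenform}
At most $C_\Lambda$ eigenvalues of $\Hodge$ lie in $[0,\Lambda]$. Every $\Lambda$-eigenform $\omega$ satisfies $\vert\omega\vert\leq C_\Lambda$ and, for every $x\in M$,
\begin{equation}\label{Eq:Sum}
\sum_{l=1}^\infty E_\omega(x,2^{-l})\leq C\int_0^1\sfP_t\vert\nabla\omega\vert^2(x)\,\rd t\leq C_\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
Every $\eta$ in the spectral subspace of $[0,\Lambda]$ equals $\sfH_1\eta'$ for some $\eta'$ with $\Vert\eta'\Vert_{L^2}\leq\mathrm e^\Lambda\Vert\eta\Vert_{L^2}$. So $\vert\eta\vert\leq C_\Lambda\Vert\eta\Vert_{L^2}$ by \eqref{Eq:Domination} and \eqref{Eq:Gauss}. As in \cite{Li}, any finite orthonormal family $(\eta_j)$ in this subspace then obeys $\sum_j\vert\eta_j\vert^2\leq n\,C_\Lambda^2$, and integration bounds its cardinality.

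Next, \eqref{Eq:Bochner} with $\psi:=\sfp(t,x,\cdot)$ gives
\[
\sfP_t\vert\nabla\omega\vert^2(x)\leq\frac12\frac{\rd}{\rd t}\sfP_t\vert\omega\vert^2(x)+\Vert\omega\Vert_{L^\infty}^2\big[\Lambda+\sfP_t\sfk(x)\big].
\]
Integrating in $t$ and using \eqref{Eq:Kato} yields the second inequality in \eqref{Eq:Sum}. For $r=2^{-l}$, the lower bound in \eqref{Eq:Gauss} shows $\smash{E_\omega(x,r)\leq C\int_{r^2}^{2r^2}\sfP_t\vert\nabla\omega\vert^2(x)\,\rd t}$. These time intervals are disjoint, which gives the first inequality.
\end{proof}

Our $L^1$-mean value inequality takes the following form.

\begin{lemma}\label{Le:MeanValue}
Let $x\in M$ and $r,\theta\in(0,1]$. Let $\eta$ be a $1$-form with $\vert\eta\vert^2\leq L\,1_{M\setminus\Ball_r(x)}+q$, where $L\geq0$ and $q\in L^1(M)$ is nonnegative. Then
\[
\vert\sfH_{\theta r^2}\eta\vert^2\leq C\,L\,\theta+C\,\theta^{-n/2}\,r^{-n}\int_Mq\dm\quad\text{on }\Ball_{r/2}(x).
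\]
\end{lemma}

\begin{proof}
For $y\in\Ball_{r/2}(x)$ we have $1_{M\setminus\Ball_r(x)}\leq4r^{-2}\,\met^2(y,\cdot)$. Apply \eqref{Eq:Domination}, and estimate the two resulting terms by \eqref{Eq:Moment} and \eqref{Eq:Gauss}, respectively.
\end{proof}

\subsection{The conical radius}

\subsubsection{Definition and positivity}

\begin{definition}\label{Def:Conical}
Let $\tau\in(0,1)$. A ball $\Ball_r(x)$ in a space from $\cM$ is \emph{$\tau$-conical} if $r\leq\tau$ and, for every $s\in(0,6]$,
\[
\Big\vert\frac{\meas[\Ball_{sr}(x)]}{\meas[\Ball_r(x)]}-s^n\Big\vert\leq\tau.
\]
Given $M_i\to M$ as in Section~\ref{Sub:Conv}, choose for every $x\in M$ points $x_i\in M_i$ converging to $x$. The \emph{conical radius} $r_{\mathrm C}(x,\tau)$ is the supremum of all $R\geq0$ such that, for every $r\in(0,R)$, the ball $\Ball_r(x_i)$ is $\tau$-conical for all sufficiently large $i$.
\end{definition}

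\begin{lemma}\label{Le:Positive}
We have $r_{\mathrm C}(x,\tau)>0$ for every $x\in M$ and every $\tau\in(0,1)$.
\end{lemma}

\begin{proof}
Given $\sigma>0$, \eqref{Eq:Volume} provides $R\in(0,\tau)$ such that $\meas[\Ball_s(x)]$ lies between $(1\pm\sigma)\,\vartheta(x)\,s^n$ for all $s\leq7R$, and $\vartheta(x)>0$. By weak convergence of the measures, all limit points of $\meas[\Ball_s(x_i)]$ lie between the same bounds for every $s\leq6R$. By monotonicity in $s$, these bounds hold for $\meas[\Ball_s(x_i)]$ itself up to an error which tends to zero uniformly in $s$. It remains to take $\sigma$ small in terms of $\tau$ and $n$.
\end{proof}

\subsubsection{Approximate radial fields}
The following is a version of a construction from \cite{CC96}. We obtain it from the heat flow, so that both classes are treated at once.

\begin{proposition}\label{Pr:Radial}
For every $\varepsilon>0$ there exists $\tau>0$ such that for every $M\in\cM$ and every $\tau$-conical ball $\Ball_r(x)\subset M$, there is $\phi\in\Dom(\Delta)$ with
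\[
\vert\rd\phi\vert\leq C\,r\quad\text{on }M,\qquad r^{-n}\int_{\Ball_{2r}(x)}\vert\Hess\phi-g\vert^2\dm\leq\varepsilon.
\]
\end{proposition}

\begin{proof}
We rescale so that $r=1$ and write $\Ball_s:=\Ball_s(x)$. The estimates \eqref{Eq:Volume}--\eqref{Eq:Moment} and \eqref{Eq:Domination} are preserved. The symbol $o(1)$ stands for quantities that tend to zero as $\tau\to0$, uniformly in all other data. The Kato bound at time $r^2\leq\tau^2$ and the lower bound in \eqref{Eq:Gauss} give, in the new units,
\begin{equation}\label{Eq:Smallk}
\int_{\Ball_3}\sfk\dm\leq C\int_{1/2}^1\sfP_s\sfk(x)\,\rd s=o(1).
\end{equation}

\emph{Step 1.} Take $\varrho$ from Lemma~\ref{Le:Comparison}, with errors $o(1)$. Thus $\boldsymbol\Delta(\varrho^2/2)\leq n'\meas$ on $\Ball_7$ for a constant $n'=n+o(1)$. Fix a smooth $\zeta\colon[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,5]$ and $\zeta=0$ on $[6,\infty)$. Put
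\[
\Psi:=\int_0^\varrho s\,\zeta(s)\,\rd s,\qquad w:=n'\,\zeta(\varrho)+\varrho\,\zeta'(\varrho)\,\vert\rd\varrho\vert^2.
\]
As $\rd\Psi=\zeta(\varrho)\,\rd(\varrho^2/2)$, we have $\boldsymbol\Delta\Psi=w\,\meas-\nu$ for a nonnegative measure $\nu$. The function $w$ is bounded by $C$, vanishes outside $\Ball_6$, and equals $n'$ on $\Ball_4$. Since $\boldsymbol\Delta\Psi$ has total mass zero and $\Ball_1$ satisfies the volume condition of Definition~\ref{Def:Conical},
\[
\nu[M]=\int_Mw\dm=n\,\meas[\Ball_1]\int_0^6\big[n\,\zeta(s)+s\,\zeta'(s)\big]\,s^{n-1}\,\rd s+o(1)=o(1).
\]
Here the last integrand is the derivative of $s^n\zeta(s)$.

\emph{Step 2.} Let $\phi:=\sfP_t\Psi$ with $t\in(0,1]$. By \eqref{Eq:Domination} and \eqref{Eq:Moment}, $\vert\rd\phi\vert\leq C$ and $\vert\phi-\Psi\vert\leq C\sqrt t$. Since $\Delta\phi=\sfP_tw-\sfP_t\nu$, \eqref{Eq:Moment} and \eqref{Eq:Gauss} give
\[
\vert\Delta\phi-n'\vert\leq C\,t+C\,t^{-n/2}\,\nu[M]\quad\text{on }\Ball_3.
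\]
The measures $\boldsymbol\Delta\Psi$ and $\Delta\phi\,\meas$ have total variation at most $C$. Integration by parts thus yields $\Vert\rd\phi-\rd\Psi\Vert_{L^2}^2\leq C\sqrt t$. Moreover, $\vert\rd\Psi\vert^2=2\Psi+o(1)$ on $\Ball_3$. Letting $t$ tend to zero sufficiently slowly with $\tau$, we get
\begin{equation}\label{Eq:Almost}
\sup_M\vert\phi-\Psi\vert+\sup_{\Ball_3}\vert\Delta\phi-n\vert+\int_{\Ball_3}\big\vert\vert\rd\phi\vert^2-2\phi\big\vert\dm=o(1).
\end{equation}

\emph{Step 3.} Fix a smooth $\beta\colon\mathbf R\to[0,1]$ with $\beta=1$ on $(-\infty,3]$ and $\beta=0$ on $[4,\infty)$, and set $\psi:=\beta(\phi)$. We have $\Psi\leq2+o(1)$ on $\Ball_2$ and $\Psi\geq9/2$ outside $\Ball_3$. So for small $\tau$, the function $\psi$ equals $1$ on $\Ball_2$, vanishes outside $\Ball_3$, and obeys $\vert\rd\psi\vert+\vert\Delta\psi\vert\leq C$. As $\delta(\psi\,\rd\phi)$ has integral zero,
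\[
\cE(\rd\phi,\psi\,\rd\phi)=\int_{\Ball_3}(n-\Delta\phi)\,\delta(\psi\,\rd\phi)\dm=o(1).
\]
Now \eqref{Eq:Bochner} for $\omega:=\rd\phi$, together with \eqref{Eq:Smallk} and \eqref{Eq:Almost}, shows
\begin{align*}
\int_M\psi\,\vert\Hess\phi\vert^2\dm&\leq\frac12\int_M\vert\rd\phi\vert^2\,\Delta\psi\dm+o(1)\\
&=\int_M\phi\,\Delta\psi\dm+o(1)=n\int_M\psi\dm+o(1).
\end{align*}
The claim follows, because on $\Ball_3$ we have
\[
\vert\Hess\phi-g\vert^2=\vert\Hess\phi\vert^2-2\,\Delta\phi+n=\vert\Hess\phi\vert^2-n+o(1).\qedhere
\]
\end{proof}

\subsection{Approximation by elementary forms}

\begin{proposition}\label{Pr:Local}
For every $\varepsilon>0$ there exists $\tau>0$, depending also on $\Lambda$, with the following property. Let $\omega$ be a $\Lambda$-eigenform on $M\in\cM$, and let $\Ball_r(x)$ be a $\tau$-conical ball with $E_\omega(x,r)\leq\tau$. Then there is a function $u$ with $\vert u\vert\leq C_\Lambda$ such that
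\[
\vert\omega-\rd\sfP_{\tau r^2}u\vert\leq\varepsilon\quad\text{on }\Ball_{r/2}(x).
\]
\end{proposition}

\begin{proof}
Let $\theta,\sigma\in(0,1)$, to be chosen below. Take $\tau\leq\min\{\theta,\sigma\}$ so small that Proposition~\ref{Pr:Radial} applies with $\sigma$ in place of $\varepsilon$, and let $\phi$ be the resulting function. Let $\chi\colon M\to[0,1]$ be $r^{-1}$-Lipschitz, equal to $1$ on $\Ball_r(x)$ and to $0$ outside $\Ball_{2r}(x)$. Define
\[
f:=\chi\,\langle\omega,\rd\phi\rangle\in\cB.
\]
By Lemma~\ref{Le:Eigenform}, $\vert f\vert\leq C_\Lambda$. By \eqref{Eq:Leibniz},
\[
\omega-\rd f=(1-\chi)\,\omega-\langle\omega,\rd\phi\rangle\,\rd\chi-\chi\,\nabla\omega(\cdot,\rd\phi)-\chi\,(\Hess\phi-g)(\cdot,\omega).
\]
The first two terms vanish on $\Ball_r(x)$ and are bounded by $C_\Lambda$. Hence
\[
\vert\omega-\rd f\vert^2\leq C_\Lambda\,1_{M\setminus\Ball_r(x)}+C_\Lambda\,1_{\Ball_{2r}(x)}\big[r^2\,\vert\nabla\omega\vert^2+\vert\Hess\phi-g\vert^2\big].
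\]
For $t:=\theta r^2$ we have $\sfH_t(\omega-\rd f)=\mathrm e^{-\lambda t}\omega-\rd\sfP_tf$ and $1-\mathrm e^{-\lambda t}\leq\Lambda\theta$. Lemma~\ref{Le:MeanValue} therefore gives
\[
\vert\omega-\rd\sfP_tf\vert^2\leq C_\Lambda\big[\theta+\theta^{-n/2}\sigma\big]\quad\text{on }\Ball_{r/2}(x).
\]
Choose first $\theta$ and then $\sigma$ so that the right-hand side is at most $\varepsilon^2$, and put $u:=\sfP_{(\theta-\tau)r^2}f$.
\end{proof}

We now come to the main result of this section.

\begin{theorem}\label{Th:Uniform}
Let $M_i\to M$ be as in Section~\ref{Sub:Conv}, and let $\omega_i$ be a $\Lambda$-eigenform on $M_i$ for every $i$. Then a subsequence of $(\omega_i)$ converges uniformly.
\end{theorem}

\begin{proof}
We claim that for every $\varepsilon>0$ there is an elementary $1$-form $S$ such that, along a subsequence,
\begin{equation}\label{Eq:Claim}
\Vert\omega_i-S_i\Vert_{L^\infty}\leq3\varepsilon.
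\end{equation}
This suffices. Indeed, we may assume that $\omega_i\to\omega$ weakly. Then \eqref{Eq:Claim} implies $\Vert\omega-S\Vert_{L^\infty}\leq3\varepsilon$ by Lemma~\ref{Le:Rules}, and a diagonal argument concludes.

Take $\tau$ from Proposition~\ref{Pr:Local} and an integer $J>C_\Lambda/\tau$, where $C_\Lambda$ is the constant in \eqref{Eq:Sum}. Given $x\in M$, use Lemma~\ref{Le:Positive} to choose $J$ distinct radii of the form $2^{-l}$ below $r_{\mathrm C}(x,\tau)$. Let $\rho(x)$ be the smallest one and put $t:=\tau\rho(x)^2$. For large $i$, all $J$ balls around $x_i$ are $\tau$-conical. By \eqref{Eq:Sum}, at least one of the radii, possibly depending on $i$, satisfies $E_{\omega_i}(x_i,r)\leq\tau$. Proposition~\ref{Pr:Local} and the semigroup property thus yield functions $u_i$ with $\vert u_i\vert\leq C_\Lambda$ and
\[
\vert\omega_i-\rd\sfP_tu_i\vert\leq\varepsilon\quad\text{on }\Ball_{\rho(x)/2}(x_i).
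\]

If $u$ is orthogonal to $\varphi_{j,i}$ for all $j\leq m$, then \eqref{Eq:Domination} and \eqref{Eq:Gauss} give
\[
\Vert\rd\sfP_tu\Vert_{L^\infty}^2\leq C\,t^{-n/2}\,\Vert\rd\sfP_{t/2}u\Vert_{L^2}^2\leq C\,t^{-n/2}\,\Vert u\Vert_{L^2}^2\,\sup_{j>m}\mu_{j,i}\,\mathrm e^{-t\mu_{j,i}}.
\]
For large $m$, the last supremum is small for all large $i$. Along a subsequence, the remaining Fourier coefficients of $\sfP_tu_i$ converge. Hence every subsequence has a further subsequence for which there is $h^x\in\cA$ with
\begin{equation}\label{Eq:LocalApprox}
\vert\omega_i-\rd h_i^x\vert\leq2\varepsilon\quad\text{on }\Ball_{\rho(x)/2}(x_i).
\end{equation}
The radius $\rho(x)$ does not depend on these subsequences.

Cover $M$ by the balls $\Ball_{\rho(x)/4}(x)$ with $x$ in a finite set $F$, and pass to a subsequence along which \eqref{Eq:LocalApprox} holds for all $x\in F$. Take a subordinate continuous partition of unity and approximate its members uniformly, up to an error $\sigma>0$, by functions $f^x\in\cA$. By \eqref{Eq:Eigenfunctions}, for large $i$ we have $\vert f_i^x\vert\leq2\sigma$ outside $\Ball_{\rho(x)/2}(x_i)$, and both $\sum_xf_i^x$ and $\sum_x\vert f_i^x\vert$ differ from $1$ by at most $2\sigma\,\#F$. Put $S:=\sum_{x\in F}f^x\,\rd h^x$. Then
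\[
\omega_i-S_i=\Big[1-\sum_{x\in F}f_i^x\Big]\,\omega_i+\sum_{x\in F}f_i^x\,(\omega_i-\rd h_i^x).
\]
The forms $\omega_i$ and $\rd h_i^x$ are bounded independently of $i$ and $\sigma$. So \eqref{Eq:Claim} holds if $\sigma$ is small enough.
\end{proof}

\section{Spectral convergence}\label{Sec:Spectral}

\subsection{A criterion for the form domain}
We keep the setting of Section~\ref{Sub:Conv}. The next result rests on the classical fact that a Sobolev function can be truncated near its zero set without increasing its energy. Since elementary forms may degenerate to different extents at different singular points, we truncate once for every possible rank.

\begin{proposition}\label{Pr:Domain}
Let $\omega$ be the limit of an admissible sequence. If $\omega$ lies in the $L^\infty$-closure of the elementary $1$-forms on $M$, then $\omega\in H$.
\end{proposition}

\begin{proof}
Let $V\subset W$ be the $\cB$-module generated by $\omega$ and the elementary $1$-forms. By Lemma~\ref{Le:Admissible} and \eqref{Eq:Module}, any $\xi,\eta\in V$ satisfy $\langle\xi,\eta\rangle\in\cB$ and \eqref{Eq:Leibniz}.

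For elementary $1$-forms $e_1,\dots,e_l$, let $G$ be the matrix with entries $\langle e_a,e_b\rangle$, and let $\Gamma(e_1,\dots,e_l):=\det G\in\cB$. For $l=0$ this is the constant $1$. We prove by descending induction on $l$ that
\begin{equation}\label{Eq:Induction}
\Gamma(e_1,\dots,e_l)\,\omega\in\Hb\quad\text{for all elementary }e_1,\dots,e_l.
\end{equation}
The case $l=0$ is the assertion. For $l=n+1$, the corresponding determinants vanish on every $M_i$, hence on $M$ by Lemma~\ref{Le:Rules}, and \eqref{Eq:Induction} is trivial.

Assume \eqref{Eq:Induction} for $l+1$, fix $e_1,\dots,e_l$, and write $\Gamma:=\Gamma(e_1,\dots,e_l)$. Using the adjugate matrix of $G$, define
\begin{equation}\label{Eq:Xi}
\xi:=\Gamma\,\omega-\sum_{a,b=1}^l(\adj G)_{ab}\,\langle\omega,e_a\rangle\,e_b\in V.
\end{equation}
The sum lies in $\Hb$ by Lemma~\ref{Le:Closure}, so it suffices to show $\xi\in H$. On $\{\Gamma>0\}$ we have $\xi=\Gamma\,\omega^\perp$, where $\perp$ denotes the pointwise projection onto the orthogonal complement of $e_1,\dots,e_l$. On $\{\Gamma=0\}$ we have $\xi=0$, because $\vert\sum_b(\adj G)_{ab}\,e_b\vert^2=\Gamma\,(\adj G)_{aa}$.

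For $s>0$ put $\psi_s:=1-s/\max\{\vert\xi\vert,s\}$. This is a Lipschitz function of $\vert\xi\vert^2$, so it belongs to $\cB$. We claim that $\psi_s\,\xi\in\Hb$. Let $L>0$ be a bound for both $\Gamma$ and $\vert\omega\vert$. On $\{\vert\xi\vert>s\}$ we have $\Gamma\geq s/L$ and $\vert\omega^\perp\vert\geq s/L$. By hypothesis, there is an elementary form $e$ with $\vert\omega-e\vert\leq s/(2L)$ on $M$. Thus
\[
\Gamma':=\Gamma(e_1,\dots,e_l,e)=\Gamma\,\vert e^\perp\vert^2\geq\frac{s^3}{4L^3}=:c\quad\text{on }\{\vert\xi\vert>s\}.
\]
Since $\psi_s$ vanishes outside this set,
\[
\psi_s\,\omega=\frac{\psi_s}{\max\{\Gamma',c\}}\,\Gamma'\omega.
\]
The fraction lies in $\cB$, and $\Gamma'\omega\in\Hb$ by the induction hypothesis. Lemma~\ref{Le:Closure} gives $\psi_s\,\omega\in\Hb$, and then $\psi_s\,\xi\in\Hb$ by \eqref{Eq:Xi}.

Finally, \eqref{Eq:Leibniz} implies Kato's inequality $\vert\rd\vert\xi\vert^2\vert\leq2\vert\xi\vert\,\vert\nabla\xi\vert$, whence $\vert\rd\psi_s\vert\,\vert\xi\vert\leq\vert\nabla\xi\vert$. By \eqref{Eq:Module},
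\[
\vert\nabla(\psi_s\,\xi)\vert\leq2\,\vert\nabla\xi\vert,\qquad\vert\delta(\psi_s\,\xi)\vert\leq\vert\delta\xi\vert+\vert\nabla\xi\vert.
\]
These bounds involve neither $s$ nor the auxiliary form $e$. By Lemma~\ref{Le:Closure}(i), $\cE(\psi_s\,\xi)$ is therefore bounded as $s\to0$. Since $\vert\psi_s\,\xi-\xi\vert\leq s$ and $\cE$ is closed, we conclude that $\xi\in H$.
\end{proof}

\subsection{Proof of the main results}\label{Sub:Proof}

\begin{proof}[Proof of Theorem~\ref{Th:Ricci}, Corollary~\ref{Cor:Unif} and Theorem~\ref{Th:Kato}]
Let $M_i\in\cM$ converge to $M$. Since $\lambda_j(M)$ depends only on $M$, we may pass to subsequences and assume the setting of Section~\ref{Sub:Conv}.

For any finite family of elementary $1$-forms, the Gram matrices with respect to $L^2$ and to $\cE$ converge as $i\to\infty$. As elementary forms are dense in $H$, the min-max principle yields
\begin{equation}\label{Eq:Upper}
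\limsup_{i\to\infty}\lambda_j(M_i)\leq\lambda_j(M)<\infty.
\end{equation}
After a diagonal argument, $\lambda_j(M_i)$ converges to some $\ell_j$ for every $j$. By Lemma~\ref{Le:Eigenform}, $\ell_j\to\infty$ as $j\to\infty$.

Let $(\omega_{j,i})_j$ be orthonormal bases of eigenforms on $M_i$. By Theorem~\ref{Th:Uniform}, we may assume that $\omega_{j,i}$ converges uniformly, hence strongly, to some $\omega_j$ for every $j$. The $\omega_j$ are orthonormal. The sequences are admissible by Lemma~\ref{Le:Eigenform}, so Proposition~\ref{Pr:Domain} gives $\omega_j\in H$. For every elementary $1$-form $S$, Lemmas~\ref{Le:Admissible} and \ref{Le:Closure}(i) and the strong convergence of $\rd S_i$ and $\delta S_i$ give
\[
\cE(\omega_j,S)=\lim_{i\to\infty}\cE(\omega_{j,i},S_i)=\ell_j\int_M\langle\omega_j,S\rangle\dm.
\]
By density, $\Hodge\omega_j=\ell_j\,\omega_j$. The min-max principle now shows $\lambda_j(M)\leq\ell_j$, and equality follows from \eqref{Eq:Upper}. In particular $\lambda_j(M)\to\infty$, so the spectrum of $M$ is discrete. The $\omega_j$ account for all eigenvalues with their multiplicities, and thus form a basis.

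We have also shown $\cE(\omega_{j,i})\to\cE(\omega_j)$. Both terms of $\cE$ are lower semicontinuous, so each of them converges. Hence $\rd\omega_{j,i}$ and $\delta\omega_{j,i}$ converge strongly.

If Corollary~\ref{Cor:Unif} or its analogue in case (K) failed, the compactness of $\smash{\overline{\cM}}$ would give two sequences in $\cM$ with a common limit whose $j$-th eigenvalues stay $\varepsilon$ apart. This contradicts what we have just proved.
\end{proof}

\begin{corollary}
In the setting of Section~\ref{Sub:Conv}, the Hodge energies converge in the sense of Mosco. Moreover, if $1$-forms $\eta_i$ converge weakly to $\eta$, then $\sfH_t\eta_i\to\sfH_t\eta$ strongly for every $t>0$.
\end{corollary}

\begin{proof}
It suffices to argue along a subsequence as above. The coefficients of $\eta_i$ in the basis $(\omega_{j,i})_j$ converge to those of $\eta$. Fatou's lemma gives $\cE(\eta)\leq\liminf_i\cE(\eta_i)$, where $\cE:=\infty$ outside $H$. The claim on $\sfH_t$ follows from $\lambda_j(M)\to\infty$. Elementary forms provide recovery sequences.
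\end{proof}

\subsection{Examples}

\begin{example}[The connection Laplacian]\label{Ex:Connection}
Let $\gamma(M)$ be the lowest eigenvalue of $\nabla^*\nabla$ on $1$-forms. On the round unit sphere, $\lambda_1(\mathbf S^2)=2$ and $\gamma(\mathbf S^2)=1$. We construct smooth, nonnegatively curved $2$-spheres $M_i$ converging to $\mathbf S^2$ with $\gamma(M_i)\to2$.

Take convex polyhedra in $\mathbf R^3$ converging to the unit ball. Their boundaries, with the intrinsic metrics, converge to $\mathbf S^2$. They are flat except for finitely many cone points of angle less than $2\pi$. Replace a small disk around each cone point by a smooth, rotationally symmetric cap of nonnegative curvature, and call the result $M_i$. If the caps are small enough, then $M_i\to\mathbf S^2$, and logarithmic cutoffs give smooth functions $\chi_i\colon M_i\to[0,1]$ which vanish on the caps and satisfy
\[
\int_{M_i}\big[\vert\rd\chi_i\vert^2+1-\chi_i^2\big]\dm\to0.
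\]

Let $\eta_i$ be a normalized eigenform of $\nabla^*\nabla$ with eigenvalue $\gamma(M_i)$. Bochner's formula gives $\gamma(M_i)\leq\lambda_1(M_i)$, and $\lambda_1(M_i)\to2$ by Theorem~\ref{Th:Ricci}. Semigroup domination \cite{HSU} and \eqref{Eq:Gauss} yield $\vert\eta_i\vert\leq\mathrm e^{\gamma(M_i)}\,\sfP_1\vert\eta_i\vert\leq C$. Since $\chi_i\eta_i$ is supported where $M_i$ is flat,
\begin{align*}
\lambda_1(M_i)\int_{M_i}\chi_i^2\,\vert\eta_i\vert^2\dm&\leq\cE(\chi_i\eta_i)=\int_{M_i}\vert\nabla(\chi_i\eta_i)\vert^2\dm\\
&=\gamma(M_i)\int_{M_i}\chi_i^2\,\vert\eta_i\vert^2\dm+\int_{M_i}\vert\rd\chi_i\vert^2\,\vert\eta_i\vert^2\dm.
\end{align*}
The last integral tends to $0$ and the first one to $1$. Thus $\gamma(M_i)\to2\neq\gamma(\mathbf S^2)$.
\end{example}

\begin{example}[Forms of degree two]\label{Ex:Kummer}
The well-known Kummer construction gives Ricci-flat metrics on the K3 surface which converge without collapsing to a flat orbifold $\mathbf T^4/\{\pm1\}$, see \cite{LS}. Along the sequence, the harmonic $2$-forms span a space of dimension $22$. Harmonic $2$-forms on the limit lift to harmonic forms on $\mathbf T^4$, so they span a space of dimension at most $6$. Hence the spectrum on $2$-forms does not converge.
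\end{example}

\end{document}
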